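\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\a{\alpha}
\def\th{\theta}
\def\k{\kappa}
\def\la{\lambda}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Convex ancient solutions of the $\k^\a$ flow]{Convex ancient solutions for flow by arbitrary positive powers of the curvature in $\mathbb R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $\a>\frac13$ the $\k^\a$ flow in $\R^2$ has, up to its symmetries, exactly one compact convex ancient solution besides the shrinking circle. For $\a\in(\frac13,\frac12]$ this solution is new, and it sweeps out the whole plane. This proves three conjectures of K.~Choi and L.~Sun. We also prove that for every $\a>0$ a non-compact convex ancient solution is a stationary line or a translator. Together with the known compact case $\a\le\frac13$, this classifies the convex ancient solutions for all $\a>0$.
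\end{abstract}

\maketitle

\section{Introduction}

Let $\a>0$. A family $\{\Gamma_t\}_{t\in I}$ of connected planar curves, with $I$ an open interval, \emph{moves by the $\k^\a$ flow} if it has parametrizations $\gamma(\cdot,t)$, of class $C^2$ in space and $C^1$ in time, such that
\begin{equation}\label{flow}
\langle\partial_t\gamma,\nu\rangle=-\k^\a .
\end{equation}
We only consider \emph{convex} solutions. By this we mean that $\Gamma_t$ is the boundary of a closed convex set $K_t$ with interior, which depends continuously on $t$ in the local Hausdorff sense. Then $\nu$ is the outer unit normal and $\k\ge0$ is the curvature. No bound on $\k$ is assumed. A solution is \emph{compact} if the sets $K_t$ are compact, and \emph{ancient} if $\inf I=-\infty$. The \emph{symmetries} of the flow are generated by rigid motions, time translations and the parabolic rescalings $K_t\mapsto\la K_{\la^{-1-\a}t}$. When $\a>1$ the equation degenerates and flat sides can persist, so we work in the larger class of \emph{weak} solutions, which are limits of smooth compact ones (Definition~\ref{weak}).

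For the curve shortening flow, $\a=1$, the convex ancient solutions are the line, the grim reaper, the circle and the Angenent oval. This is due to Daskalopoulos, Hamilton and \v Se\v sum \cite{DHS} in the compact case and to Bourni, Langford and Tinaglia \cite{BLT}, building on X.-J.~Wang \cite{Wang}, in general. For $\a\in(\frac12,1)$, Bourni, Clutterbuck, Nguyen, Stancu, Wei and Wheeler \cite{BCNSWW} constructed a compact ancient solution in a strip and showed, using \cite{CCD}, that the non-compact ones translate. They classified the compact ones for $\a\in(\frac23,1)$. For $\a=\frac13$ the compact convex ancient solutions are the shrinking ellipses \cite{ChenAff,Ivaki}, and for $\a<\frac13$ they were classified by K.~Choi and Sun \cite{CS}.

In the compact case this leaves three ranges, and Choi and Sun made a conjecture for each of them \cite[Conjectures 1--3]{CS}. For $\a\in(\frac13,\frac12]$ there should be an essentially unique non-circular solution, sweeping out the plane. For $\a\in(\frac12,\frac23]$ the only non-circular solution should be that of \cite{BCNSWW}. For $\a>1$ it should be the \emph{paper clip}, which consists of two translators joined along their flat sides (see also \cite{CCN}). We prove all three conjectures, and we settle the non-compact case for every power.

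\begin{theorem}\label{thm1}
For every $\a>\frac13$ the $\k^\a$ flow has a compact convex ancient weak solution $\{O_t\}_{t<0}$ which is not a shrinking circle. For $\a\in(\frac13,\frac12]$ it is smooth and strictly convex, and $\bigcup_{t<0}O_t=\R^2$.
\end{theorem}

\begin{theorem}\label{thm2}
For every $\a>\frac13$, a compact convex ancient solution of the $\k^\a$ flow, classical or weak, is up to symmetries either the shrinking circle or $\{O_t\}$.

For every $\a>0$, a non-compact convex ancient solution, classical or weak, is up to symmetries either the stationary line or the translator $\{G_t\}$ defined in \eqref{translator}.
\end{theorem}

The one-parameter family in \cite[Conjecture 1]{CS} thus consists of the time translates of $\{O_t\}$. Comparing Theorem~\ref{thm2} with the known examples gives the following list.

\begin{corollary}\label{cor}
For $\a>\frac13$ there are, up to symmetries, exactly four convex ancient weak solutions: the line, the translator, the circle and $\{O_t\}$. The last one
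\begin{itemize}
\item[(i)] sweeps out $\R^2$ if $\a\in(\frac13,\frac12]$;
\item[(ii)] is the solution in a strip constructed in \cite{BCNSWW} if $\a\in(\frac12,1]$;
\item[(iii)] is the paper clip if $\a>1$.
\end{itemize}
For $\a>1$ only the line and the circle are of class $C^\infty$.
\end{corollary}

Wang \cite{Wang} and S.~Chen \cite{Chen} proved that for $\a\in(\frac12,1]$ a compact convex ancient solution which sweeps out the plane is a circle. By (i), the threshold $\frac12$ is sharp.

The uniqueness proof in \cite{BCNSWW} places two solutions in the same strip and compares their lengths up to a bounded error, which is where $\a>\frac23$ is needed. We place the two solutions \emph{across} each other instead, and then no precise asymptotics are required. A non-circular ancient solution is long and thin at very negative times. If two thin bodies cross transversally, the difference of their support functions changes sign at most four times. By Sturm's theorem this bound persists at all later times, and by a small rotation it holds for any two non-circular ancient solutions in any position. On the other hand, the symmetries provide five parameters, which we use to match the first five Fourier coefficients of the two support functions. The Sturm--Hurwitz theorem then forces the difference to vanish.

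Counting sign changes is a classical tool for curve flows \cite{Angenent}, and using symmetries to remove the low modes of the difference of two ancient solutions is familiar from \cite{ADS}. Our construction of $\{O_t\}$ follows the scheme of White \cite{White} and Haslhofer--Hershkovits \cite{HH}, in which long initial data are flowed and normalized at a time of prescribed eccentricity. In the non-compact case we approximate by compact solutions, as in \cite{CCD2}. We then combine the Harnack inequality with the fact that the displacement of the curve tends to zero along its two ends.

Section~\ref{sec:ancient} introduces weak solutions and contains the estimates for long convex bodies. Theorem~\ref{thm1} is proved in Section~\ref{sec:construction}, and Theorem~\ref{thm2} and Corollary~\ref{cor} in Section~\ref{sec:classification}.

\section{Convex solutions of the $\k^\a$ flow}\label{sec:ancient}

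A \emph{body} is a closed convex set $K\subsetneq\R^2$ with non-empty interior. It is \emph{regular} if it is compact and its boundary is smooth with positive curvature. For compact $K$ we write $A$, $P$ and $w$ for the area, the perimeter and the least width of a strip containing $K$. If $d$ is the diameter, then $wd/2\le A\le wd$ and $2d\le P\le\pi d$, so
\begin{equation}\label{AwP}
\frac{wP}{2\pi}\le A\le\frac{wP}{2}.
\end{equation}
We put $\nu(\th)=(\sin\th,-\cos\th)$ and denote by $h_K(\th)=\sup_{p\in K}\langle p,\nu(\th)\rangle$ the support function. For regular bodies $h_{\th\th}+h=1/\k$, and \eqref{flow} becomes
\begin{equation}\label{heq}
h_t=-\k^\a=-(h_{\th\th}+h)^{-\a}.
\end{equation}
Solutions of \eqref{heq} obey the comparison principle. We use the following results of Andrews; see \cite{AGN} for an extension of the convergence to a homothetic solution to all dimensions.

\begin{theorem}[\cite{BA98,BA03}]\label{Andrews}
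Let $\a>0$. A regular body $C$ generates a unique smooth solution $\{C_t\}_{0\le t<T(C)}$, which consists of regular bodies and shrinks to a point as $t\to T(C)<\infty$. If $\a>\frac13$, then $C_t$ converges to a disc after rescaling to fixed area. If $\a\le1$, then every compact body is the Hausdorff limit, as $t\to0$, of a smooth solution consisting of regular bodies for $t>0$.
\end{theorem}

We also use the Harnack inequality \cite{Chow,BA94}: for a smooth solution of regular bodies which starts at time $t_0$, and for each fixed $\th$,
\begin{equation}\label{Harnack}
(t-t_0)^{\frac{\a}{1+\a}}\k^\a(\th,t)\quad\text{is non-decreasing in }t .
\end{equation}

\subsection*{Weak solutions}
An \emph{exhaustion} of a body $K$ is an increasing sequence of regular bodies $C^j\subset\inte K$ whose interiors cover $\inte K$. We set
\[
T(K)=\lim_{j\to\infty}T(C^j),\qquad \Phi_t(K)=\overline{\bigcup_{j:\,T(C^j)>t}C^j_t}\quad\text{for }0\le t<T(K).
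\]
By the comparison principle these do not depend on the exhaustion.

\begin{definition}\label{weak}
A family $\{K_t\}_{t\in I}$ of bodies with connected boundaries is a \emph{weak solution} if $t-s<T(K_s)$ and $K_t=\Phi_{t-s}(K_s)$ for all $s<t$ in $I$.
\end{definition}

For compact bodies these are the viscosity solutions of \cite{BA00}. The following properties are standard (cf.\ \cite[Section 2]{CCN}).

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] $T$ and $\Phi_t$ are monotone under inclusion and compatible with isometries and parabolic rescalings. Moreover $\Phi_0(K)=K$, and $\Phi_t(K)$ decreases in $t$.
\item[(ii)] If $\inte\Phi_s(K)$ contains the closed disc $B_r$ about the origin and $\mu\in(0,1)$, then $(1-\mu)\Phi_s(K)\subset\Phi_{s+\sigma}(K)$ whenever $0\le(1+\a)\sigma<(\mu r)^{1+\a}$.
\item[(iii)] On compact bodies, $T(K)$ and $\Phi_t(K)$ are continuous in $(t,K)$, and they extend the smooth flow of regular bodies. They satisfy $T(\Phi_sK)=T(K)-s$ and $\Phi_t\Phi_s=\Phi_{t+s}$.
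\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is immediate from the definition. In (ii), $B_r\subset C^j_s$ for large $j$. For $p\in C^j_s$ the disc $(1-\mu)p+\mu B_r$ lies in $C^j_s$, and comparison with a shrinking circle puts its center in $C^j_{s+\sigma}$.

In (iii), continuity in $t$ follows from (ii). If $0\in\inte K$ and $\la>1$, every body $K'$ close to $K$ satisfies $\la^{-1}K\subset K'\subset\la K$, so (i) gives joint continuity. A regular body is exhausted by smaller homothetic copies of itself, so $\Phi_t$ extends the smooth flow. The last two identities follow by approximation.
\end{proof}

In particular, by Theorem~\ref{Andrews}, compact weak solutions are smooth and consist of regular bodies when $\a\le1$.

\subsection*{Estimates for long bodies}
A circle with lifetime $T$ has radius comparable to $T^{1/(1+\a)}$. The next two estimates show that a thin body with lifetime $T$ is much narrower than this, and that both of its tips travel much farther.

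\begin{proposition}\label{lifetime}
There is a constant $C_\a$ such that every compact body satisfies
\[
w^{1+\a}\le C_\a\,(w/P)^{\min\{\a,1\}}\,T .
\]
\end{proposition}

\begin{proof}
By continuity we may assume that the body is regular. Along the flow,
\begin{equation}\label{AP}
A'=-\int\k^\a\,ds=-\int\k^{\a-1}d\th,\qquad P'=-\int\k^\a d\th .
\end{equation}
If $\a\le1$, H\"older's inequality gives $-A'\le(2\pi)^\a P^{1-\a}$. Since $P$ decreases, the initial body satisfies $A\le(2\pi)^\a P^{1-\a}T$. If $\a\ge1$, it satisfies
\[
A=\int_0^T\!\!\int\k^{\a-1}d\th\,dt\le(2\pi T)^{\frac1\a}\Big(\int_0^T\!\!\int\k^\a d\th\,dt\Big)^{1-\frac1\a}=(2\pi T)^{\frac1\a}P^{1-\frac1\a}.
\]
By \eqref{AwP} we get $wP^\a\le C_\a T$ in the first case and $w^\a P\le C_\a T$ in the second.
\end{proof}

\begin{proposition}\label{tip}
Let a compact body $K$ lie in a strip of width $w$ parallel to the unit vector $v$. If $z\in\Phi_t(K)$, then
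\[
\max_{p\in K}\langle p-z,v\rangle\ge t\,w^{-\a}-w .
\]
\end{proposition}

\begin{proof}
We may assume that $K$ is regular, that $v=e_2$ and that the strip is $\{|x|\le w/2\}$. The level sets of $F(x,y)=y-\sqrt{w^2-x^2}$ are circular arcs of radius $w$, and $|\nabla F|\ge1$. At a point where $F$ attains its maximum over $\Phi_t(K)$ we therefore have $\k\ge1/w$ and $\langle\nabla F,\nu\rangle\ge1$. So this maximum decreases at rate at least $w^{-\a}$. The claim follows because $y-w\le F\le y$.
\end{proof}

Let now $K$ be a non-compact body. Its recession cone $\{v:K+v\subset K\}$ is non-trivial. If $K$ contains no line, the angles $\th$ such that $\langle\nu(\th),v\rangle<0$ for all non-zero $v$ in this cone form an interval
\[
\Theta(K)=(a,b),\qquad 0<b-a\le\pi .
\]
On this interval $h_K$ is finite and continuous, the supremum defining it is attained, and its values determine $K$.

\begin{proposition}\label{ends}
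Let $K$ be a non-compact body. Then $T(K)=\infty$, and $\Phi_t(K)$ has the same recession cone as $K$. If $K$ contains a line, then $\Phi_t(K)=K$. Otherwise, with $\Theta(K)=(a,b)$ and for each $t>0$,
\[
h_K(\th)-h_{\Phi_t(K)}(\th)\to0\quad\text{as }\th\to a\text{ and as }\th\to b .
\]
\end{proposition}

\begin{proof}
Let $Q$ be a rectangle with sides $r$ and $M$. By Proposition~\ref{lifetime}, $T(Q)\to\infty$ as $M\to\infty$ with $r$ fixed. By symmetry and convexity, the center of $Q$ belongs to $\Phi_t(Q)$ for all $t<T(Q)$. Since $K$ contains a half-strip, $T(K)=\infty$. If $K$ contains a line, each interior point is the center of arbitrarily long rectangles of a fixed width in $K$, so $\Phi_t(K)=K$. The recession cone is preserved because $\Phi_t(K)\subset K$ and because $K+v\subset K$ implies $\Phi_t(K)+v\subset\Phi_t(K)$.

For the last claim it suffices, by reflection, to treat $\th\to b$. After a rigid motion $b=0$, so that $e_1$ is in the recession cone, and $K\supset[0,\infty)\times[-r,r]$ for some $r>0$. Fix $\la\in(0,1)$, and choose $M$ so that $r\times M$ rectangles have lifetime greater than $\la^{-1-\a}t$.

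For $\th<0$ close to $0$, let $p=(x,y)\in K$ realize $h_K(\th)$. The coordinate $x$ is non-decreasing in $\th$, so $x\ge-C$ for some $C\ge 0$ independent of $\th$. By convexity, $K$ contains all points $(x',y')$ such that $x'\ge\max\{x,0\}$ and $y'$ lies in the convex hull of $\{y\}\cup[-r,r]$. Hence it contains an $r\times M$ rectangle $Q$ whose center $z$ satisfies $|z_1-x|\le C+M$ and $|z_2-y|\le r$. The rectangle $(1-\la)p+\la Q$ also lies in $K$, and its lifetime exceeds $t$. Thus $(1-\la)p+\la z\in\Phi_t(K)$, and
\[
0\le h_K(\th)-h_{\Phi_t(K)}(\th)\le\la\langle p-z,\nu(\th)\rangle\le\la\big(r+(C+M)|\sin\th|\big).
\]
Let $\th\to0$ and then $\la\to0$.
\end{proof}

This control at the ends replaces a curvature bound in the maximum principle.

\begin{proposition}\label{classical}
Every classical convex solution is a weak solution.
\end{proposition}

\begin{proof}
We may assume that $0\in I$, and we must show that $K_t=\Phi_t(K_0)$ for $t>0$.

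First, $K_t$ decreases. Indeed, fix $p$, let $d(t)=\dist(p,K_t)$, and suppose that $d(t)>0$, with nearest point $\gamma(x,t)$. Then $d(s)\le|p-\gamma(x,s)|$ with equality at $s=t$, where the right side has derivative $\k^\a\ge0$. So the continuous function $d$ has non-negative lower left derivative wherever it is positive, and it cannot return to zero.

Next, let $C\subset\inte K_0$ be regular and let $\mu>1$. At a first contact of $\Gamma_t$ with $C_{\mu t}$, the curve $\Gamma_t$ would have curvature at most the curvature $\k_C$ of $\partial C_{\mu t}$ and inward speed at least $\mu\k_C^\a$. This contradicts \eqref{flow}. Letting $\mu\to1$ we obtain $\Phi_t(K_0)\subset K_t\subset K_0$. If $K_0$ contains a line, Proposition~\ref{ends} finishes the proof.

Otherwise fix $t_1\in I$ with $0<t_1<T(K_0)$, and put the origin in the interior of $\Phi_{t_1}(K_0)$. Let $h$ and $\hat h$ be the support functions of $K_t$ and $\Phi_t(K_0)$. Fix $\la>1$ and $0<\mu<\la^{-1-\a}$. If $K_0$ is compact, let $J$ be the whole circle. If not, let $J\subset\Theta(K_0)$ be a compact interval. Since $\hat h(\cdot,t_1)$ has a positive lower bound, Proposition~\ref{ends} gives $h(\cdot,0)<\la\hat h(\cdot,t_1)$ on $\partial J$ for all sufficiently large $J$. For $C$ far enough along an exhaustion of $K_0$, the function
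\[
g(\th,t)=\la\,h_{C_{\mu t}}(\th)
\]
therefore satisfies $g>h$ on $(J\times\{0\})\cup(\partial J\times[0,t_1])$. By the choice of $\mu$,
\begin{equation}\label{strict}
g_t>-(g_{\th\th}+g)^{-\a}.
\end{equation}
The function $h$ is continuous on $J\times[0,t_1]$, because the points realizing it stay in a bounded set. Suppose that it first reaches $g$ at $(\th_0,t_0)$, and let $\gamma(x_0,t_0)$ realize $h(\th_0,t_0)$. Then $g(\th,t)-\langle\gamma(x,t),\nu(\th)\rangle$ is non-negative for $t\le t_0$ and vanishes at $(x_0,\th_0,t_0)$. Its time derivative there gives $g_t+\k^\a\le0$. The determinant of its Hessian in $(x,\th)$ gives $\k\,(g_{\th\th}+g)\ge1$. These contradict \eqref{strict}.

Hence $h(\th,t_1)\le\la\hat h(\th,\mu t_1)$ on $J$. We enlarge $J$, let $\la,\mu\to1$ and use Lemma~\ref{basic}(ii) to conclude that $K_{t_1}=\Phi_{t_1}(K_0)$. Finally, if $K_0$ is compact then $I$ contains no $t\ge T(K_0)$, since such a $t$ would satisfy $0<T(K_t)\le T(K_0)-t_1$ for all $t_1<T(K_0)$.
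\end{proof}

\begin{remark}
The continuity of $K_t$, which we included in the definition of a classical solution, is automatic. It holds at each time at which $\Gamma_t$ is not a line, because $K_t$ is then both the convex hull of $\Gamma_t$ and the intersection of its tangent half-planes. Let $(t_1,t_2)$ be a maximal interval of such times, so that the solution is weak there, and let $s\in(t_1,t_2)$. If $t_2\in I$, the line $\Gamma_{t_2}$ lies in $K_s$. If $t_1\in I$, the interiors of the sets $K_t$, $t_1<t<s$, cover a strip, and long rectangles as in Proposition~\ref{ends} show again that $K_s$ contains a line. Both are impossible. So either no $\Gamma_t$ is a line, or the solution is a stationary line.
\end{remark}

From now on ``solution'' means weak solution.

\subsection*{The translator and the paper clip}
The curve
\begin{equation}\label{translator}
\th\mapsto\int_0^\th(\cos u,\sin u)\,(\cos u)^{-1/\a}\,du,\qquad|\th|<\tfrac\pi2,
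\end{equation}
has $\k^\a=\cos\th=-\langle\nu,e_2\rangle$. For $\a\le1$ it is complete, and we call it $G_0$. It is an entire graph if $\a\le\frac12$ and lies in a strip if $\a>\frac12$. For $\a>1$ it has finite length, and we obtain a convex $C^2$ curve $G_0$ by attaching two upward vertical rays. In all cases $G_t=G_0+te_2$ solves \eqref{flow}; see Urbas \cite{Urbas}.

For $\a>1$ and very negative $t$, the union of $G_t\cap\{y\le0\}$ with its mirror image in the $x$-axis is a compact classical solution. Its continuation by $\Phi$ is the paper clip of \cite{CS}. At distance $s$ from a flat side, the curvature of these curves is comparable to $s^{1/(\a-1)}$. So for $\a>1$ neither $G_0$ nor the paper clip is $C^\infty$.

\subsection*{Compact ancient solutions are thin}
We measure the elongation of a compact convex set $K$ with more than one point by
\[
\rho(K)=3\,\Big|\int_0^{2\pi}h_K(\th)e^{2i\th}d\th\Big|\Big/\int_0^{2\pi}h_K(\th)\,d\th .
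\]
This quantity is continuous, is invariant under similarities and vanishes on discs. In terms of the length measure $dS=(h_K''+h_K)\,d\th\ge0$ it equals $|\int e^{2i\th}dS|/\int dS$. Thus $\rho\le1$, with equality exactly for segments. By the Blaschke selection theorem and \eqref{AwP}, along any sequence of compact bodies,
\begin{equation}\label{equiv}
\rho\to1\iff w/P\to0\iff P^2/A\to\infty .
\end{equation}

\begin{proposition}\label{thin}
Let $\a>\frac13$, and let $\{K_t\}$ be a compact ancient solution which is not a shrinking circle. Then, as $t\to-\infty$,
\[
\rho(K_t)\to1\qquad\text{and}\qquad w(K_t)=o\big(|t|^{\frac1{1+\a}}\big).
\]
\end{proposition}

\begin{proof}
Since $T(K_t)+t$ is constant, the second claim follows from the first by Proposition~\ref{lifetime}. Suppose that the first fails, so that $\mathcal I=P^2/A$ is less than some $\Lambda$ along a sequence $t_j\to-\infty$.

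If $\a\le1$, the solution is smooth and we can quote \cite{CS}. The entropy of a compact body is
\[
\mathcal E_\a(K)=\sup_{z\in\inte K}\log\Big(\frac1{2\pi}\int h_{K-z}^{1-1/\a}d\th\Big)^{\frac{\a}{\a-1}}-\frac12\log\frac{A}{\pi},
\]
with the geometric mean in place of the power mean when $\a=1$. It is non-increasing along smooth solutions \cite[Theorem 3.1]{AGN}, and it is at most $\frac12\log(\pi\mathcal I)$ because $h_{K-z}\le P$. So $\mathcal E_\a(K_t)$ is bounded above as $t\to-\infty$. By \cite[Theorem 1.3]{CS}, a smooth compact convex ancient solution with $\a>\frac13$ and with this property is a shrinking circle, a contradiction.

If $\a>1$, we use Gage's inequality \cite{Gage83,Gage84}. It states that regular bodies satisfy $(1-F)\int\k^2ds\ge\pi P/A$ for a functional $F\ge0$, and that a bounded sequence of bodies of area $\pi$ with $F\to0$ converges, up to translations, to a disc. Consequently, for each $\eta>0$ there is $\delta>0$ such that
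\[
\int\k^2ds\ge(1+\delta)\frac{\pi P}{A}\qquad\text{whenever }4\pi+\eta\le\mathcal I\le\Lambda .
\]
Chebyshev's inequality gives $2\pi\int\k^\a d\th\ge\int\k^{\a-1}d\th\int\k\,d\th$. With \eqref{AP} we find, along smooth solutions of regular bodies,
\[
\frac{d}{dt}\log\mathcal I\le\frac{A'}{A}\Big(\frac{A}{\pi P}\int\k^2ds-1\Big).
\]
So $\mathcal I$ is non-increasing, and so is $\mathcal IA^{-\delta}$ as long as $4\pi+\eta\le\mathcal I\le\Lambda$. Some $K_{t_0}$ is not a disc, and we choose $\eta$ with $\mathcal I(K_{t_0})>4\pi+\eta$. Applying the above to an exhaustion of $K_{t_j}$ and passing to the limit, we get
\[
\mathcal I(K_{t_0})\le\Lambda\big(A(K_{t_0})/A(K_{t_j})\big)^\delta .
\]
But $T(K_{t_j})\to\infty$ forces $P(K_{t_j})\to\infty$, and hence $A(K_{t_j})\to\infty$. This is again a contradiction.
\end{proof}

\section{Constructing the ancient oval}\label{sec:construction}

In this section $\a>\frac13$. We take a sequence of solid ellipses, symmetric in both coordinate axes, with $\rho>\frac12$ and $\rho\to1$. Their flows keep both symmetries. By Theorem~\ref{Andrews} each of them shrinks to the origin, with $\rho$ tending to $0$. We translate time so that extinction occurs at $t=0$, and rescale so that $t=-1$ is the last time at which $\rho=\frac12$. This gives smooth solutions $\{K^j_t\}_{T_j\le t<0}$, with $T_j<-1$ and support functions $h_j$, such that
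\begin{equation}\label{normal}
\rho(K^j_{T_j})\to1,\qquad\rho(K^j_{-1})=\tfrac12,\qquad\rho(K^j_t)<\tfrac12\ \text{ for }-1<t<0 .
\end{equation}

\begin{proposition}\label{estimates}
There are constants $c,C>0$, independent of $j$, such that
\begin{itemize}
\item[(i)] $c\le h_j(\th,-1)\le C$;
\item[(ii)] $h_j(\th,t)\le(1+\a)\,C\,|t|$ for $T_j\le t\le-1$;
\item[(iii)] $T_j\to-\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{equiv} and \eqref{normal}, the ratio $P/w$ of $K^j_{-1}$ is bounded. By central symmetry $B_{w/2}\subset K^j_{-1}\subset B_{P/4}$. The lifetime of this body is $1$, so comparison with circles gives $(w/2)^{1+\a}\le1+\a\le(P/4)^{1+\a}$. This proves (i).

By \eqref{Harnack}, $h_j(\th,\cdot)$ is a concave function of $\tau(t)=(t-T_j)^q$, where $q=\frac1{1+\a}$. It tends to $0$ as $t\to0$. Hence, for $t\le-1$,
\[
h_j(\th,t)\le\frac{\tau(0)-\tau(t)}{\tau(0)-\tau(-1)}\,h_j(\th,-1)\le(1+\a)\,|t|\,h_j(\th,-1),
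\]
where we used $qx\le1-(1-x)^q\le x$ for $x\in[0,1]$. This proves (ii).

The bodies $K^j_{T_j}$ contain $B_c$ and have $w/P\to0$, so their diameters tend to infinity. Now (iii) follows from (ii) with $t=T_j$.
\end{proof}

The next result contains Theorem~\ref{thm1}.

\begin{theorem}\label{oval}
For every $\a>\frac13$ there is a compact ancient solution $\{O_t\}_{t<0}$, symmetric in both coordinate axes, with $T(O_t)=-t$ and
\begin{equation}\label{rhoO}
\lim_{t\to-\infty}\rho(O_t)=1,\qquad\rho(O_{-1})=\tfrac12,\qquad\rho(O_t)\le\tfrac12\ \text{ for }-1\le t<0 .
\end{equation}
If $\a\le1$, it is smooth and strictly convex, and its tips are asymptotic to the translator in the sense that, after a rotation,
\begin{equation}\label{tips}
\k^\a(\th,t)/\k^\a(0,t)\to|\cos\th|\quad\text{uniformly as }t\to-\infty .
\end{equation}
If $\a\le\frac12$, then $\bigcup_{t<0}O_t=\R^2$.
\end{theorem}

\begin{proof}
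By Proposition~\ref{estimates} and the Blaschke selection theorem, along a subsequence $K^j_{-n}$ converges to a compact body for every integer $n\ge1$. By Lemma~\ref{basic}(iii), $K^j_t$ then converges for every $t<0$, and the limits $O_t$ form a solution with $T(O_t)=-t$. The symmetries and the last two statements in \eqref{rhoO} pass to the limit. So does the bound $h(\th,t)\le C'|t|$ for $t\le-1$. The solution is not a circle, so Proposition~\ref{thin} gives the first statement in \eqref{rhoO}.

Let $\a\le1$, so that the solution is smooth, and put $u=\k^\a$. Letting $t_0\to-\infty$ in \eqref{Harnack} gives $u_t\ge0$. Therefore
\begin{equation}\label{uh}
|t|\,u(\th,t)\le\int_t^0u(\th,s)\,ds=h(\th,t).
\end{equation}
By \eqref{heq} we have $u_t=\a\k^{1+\a}(u_{\th\th}+u)$. So $u(\cdot,t)$ is the support function of a convex set symmetric in both axes, which gives
\[
u(0,t)|\cos\th|\le u(\th,t)\le u(0,t)|\cos\th|+u(\tfrac\pi2,t)|\sin\th| .
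\]
As $O_t$ is symmetric and becomes thin, we may assume after a rotation by $\frac\pi2$ that $b(t):=h(\frac\pi2,t)=o(h(0,t))$. Then $b(t)\le w(O_t)$ for very negative $t$. Since $O_t$ lies in a strip of width $2b$, we have $\max_\th u\ge b^{-\a}$. By \eqref{uh} and Proposition~\ref{thin},
\[
u(\tfrac\pi2,t)\big/\max_\th u(\th,t)\le b^{1+\a}/|t|\to0,
\]
and \eqref{tips} follows.

Finally, let $\a\le\frac12$. The set $\bigcup_tO_t$ is convex, unbounded and centrally symmetric. If it is not $\R^2$, it lies in a strip, which we may take to be $\{|x|\le W\}$. Then $h(\th,t)\le W+C'|t||\cos\th|$ for $t\le-1$, and \eqref{uh} gives
\[
2W\ge\int_{-\pi/2}^{\pi/2}\frac{\cos\th}{\k(\th,t)}\,d\th\ge\int_{-\pi/2}^{\pi/2}\frac{\cos\th\,d\th}{\big(W/|t|+C'\cos\th\big)^{1/\a}} .
\]
As $t\to-\infty$ the right side tends to infinity, because $1-\frac1\a\le-1$. This is a contradiction.
\end{proof}

\section{Classification of convex ancient solutions}\label{sec:classification}

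We begin with the non-compact case, where $\a$ is unrestricted.

\begin{theorem}\label{noncompact}
Let $\a>0$. A non-compact ancient solution is a stationary line or, up to symmetries, the translator $\{G_t\}$.
\end{theorem}

\begin{proof}
By Proposition~\ref{ends} all the bodies $K_t$ have the same recession cone. If they contain a line, the solution is stationary, and $\Gamma_t$ is a line because it is connected. Otherwise, after a rotation, $\Theta(K_t)=(-\beta,\beta)$ for all $t$, where $0<\beta\le\frac\pi2$. Let $h$ be the support function.

Fix $t_0\in I$, and flow an exhaustion of $K_{t_0}$ starting at time $t_0$. Let $h_j$ and $\k_j$ be the support functions and curvatures. For each $t\ge t_0$ in $I$, $h_j(\cdot,t)$ increases to $h(\cdot,t)$, locally uniformly on $(-\beta,\beta)$ by Dini's theorem. For $t_0<s<t$, \eqref{Harnack} says that
\[
(\partial_\th^2+1)\Big(h_j(\cdot,s)-\Big(\frac{s-t_0}{t-t_0}\Big)^{\frac1{1+\a}}h_j(\cdot,t)\Big)\ge0 .
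\]
Letting $j\to\infty$ and then $t_0\to-\infty$, we see that $D=h(\cdot,s)-h(\cdot,t)\ge0$ satisfies $D''+D\ge0$ in the sense of distributions. Equivalently,
\[
f(\tan\th)=D(\th)/\cos\th
\]
defines a convex function $f\ge0$. By Proposition~\ref{ends}, $D(\th)\to0$ as $\th\to\pm\beta$. If $\beta<\frac\pi2$, then $f$ tends to zero at both ends of its interval, so $f=0$. If $\beta=\frac\pi2$, then $f(q)=o(|q|)$ as $q\to\pm\infty$, so $f$ is constant. In both cases $K_t=K_s+c(s,t)e_2$ with $c(s,t)\ge0$. Since $\Phi$ commutes with translations, $c(s,t)$ depends only on $t-s$. It is additive and non-negative, hence linear. Thus there is $c\ge0$, with $c=0$ if $\beta<\frac\pi2$, such that
\[
h(\th,s)-h(\th,t)=c\,(t-s)\cos\th .
\]

It remains to identify the shape. For fixed $t>t_0$ and small $\sigma>0$, \eqref{heq} and \eqref{Harnack} give
\begin{align*}
\k_j^\a(\th,t)&\ge(1-O(\sigma))\,\frac{h_j(\th,t-\sigma)-h_j(\th,t)}{\sigma},\\
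\k_j^\a(\th,t)&\le(1+O(\sigma))\,\frac{h_j(\th,t)-h_j(\th,t+\sigma)}{\sigma},
\end{align*}
with errors independent of $j$ and $\th$. Hence $\k_j^\a(\cdot,t)\to c\cos\th$ locally uniformly. Also $1/\k_j\to h_{\th\th}+h$ as distributions, which rules out $c=0$. So $c>0$, $\beta=\frac\pi2$ and $h_{\th\th}+h=(c\cos\th)^{-1/\a}$. The support function of the body bounded by $c^{-1/\a}G_0$ solves the same linear equation on the same interval, so the two bodies differ by a translation.
\end{proof}

We turn to the compact case. For a continuous function $f$ on the circle, let $Z(f)$ be its number of sign changes. This is the supremum of the even numbers $2k$ for which $f$ takes non-zero values of alternating sign at some $2k$ cyclically ordered points. The condition $Z(f)\ge6$ is open in the uniform norm. We use two classical facts.

The first is \emph{Sturm's theorem} (see \cite{Angenent}): $Z(f(\cdot,t))$ is non-increasing in $t$ for a smooth periodic solution of $f_t=a(\th,t)(f_{\th\th}+f)$ with $a$ smooth and positive. By \eqref{heq}, it applies to the difference of the support functions of two smooth solutions of regular bodies.

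The second is the \emph{Sturm--Hurwitz theorem}: if $Z(f)\le4$ and $f$ is orthogonal to all trigonometric polynomials of degree at most $2$, then $f=0$. Indeed, if $Z(f)=2k\le4$, there are $\th_1,\dots,\th_{2k}$ such that $f(\th)\prod_i\sin\frac{\th-\th_i}2$ does not change sign, and the product of the sines is a trigonometric polynomial of degree $k$.

\begin{lemma}\label{cross}
Let $L$ and $L'$ be compact bodies. Suppose that, in some linear coordinates $(x,y)$ on $\R^2$,
\begin{itemize}
\item[(i)] $L\subset\{|y|<1\}$, and $L$ meets both $\{x>3\}$ and $\{x<-3\}$;
\item[(ii)] $L'\subset\{|x|<1\}$, and $L'$ meets both $\{y>3\}$ and $\{y<-3\}$.
\end{itemize}
Then $Z(h_L-h_{L'})\le4$.
\end{lemma}

\begin{proof}
Put $H(q_1,q_2)=\max_{L}(q_1x+q_2y)$, and define $H'$ in the same way for $L'$. The zeros of $h_L-h_{L'}$ correspond to the rays on which $H=H'$. The coordinate axes contain no such ray. By the symmetry of the hypotheses, it suffices to show that $f(q)=H(q,1)-H'(q,1)$ has at most one zero in $(0,\infty)$.

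Let $q>0$ be a zero, and let $m$ be the common value of $H(q,1)$ and $H'(q,1)$. By (i) and (ii), $m>3q-1$ and $m>3-q$, so $m>q+1$. If $(x,y)\in L$ and $(x',y')\in L'$ are any points at which the two maxima are attained, then
\[
q(x-x')=m-y-qx'>m-1-q>0 .
\]
Each one-sided derivative of the convex functions $H(\cdot,1)$ and $H'(\cdot,1)$ at $q$ is the first coordinate of such a point. So both one-sided derivatives of $f$ are positive at every zero, and there is at most one zero.
\end{proof}

\begin{proposition}\label{four}
Let $\a>\frac13$, and let $\{K_t\}$ and $\{K'_t\}$ be compact ancient solutions, neither of which is a shrinking circle. Then $Z(h_{K_t}-h_{K'_t})\le4$ whenever both are defined.
\end{proposition}

\begin{proof}
Suppose that $Z\ge6$ at some time $t_0$. Take $t_j\to-\infty$, and let $v_j$ and $v'_j$ be unit vectors parallel to narrowest strips containing $K_{t_j}$ and $K'_{t_j}$. Along a subsequence, $v_j\to v$ and $v'_j\to v'$. Rotating the whole solution $\{K'_t\}$ by a small angle preserves the inequality $Z\ge6$ at $t_0$. We may therefore assume that $v$ and $v'$ are linearly independent.

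Let $R_j=|t_j|^{1/(1+\a)}$, $L_j=R_j^{-1}K_{t_j}$ and $L'_j=R_j^{-1}K'_{t_j}$. Fix $z\in K_{t_0}$. By Proposition~\ref{thin}, $w_j=w(K_{t_j})=o(R_j)$. Since $z\in K_{t_j}$, the body $L_j$ lies within distance $o(1)$ of the line $\R v_j$. By Proposition~\ref{tip}, for both signs,
\[
\max_{p\in L_j}\langle p,\pm v_j\rangle\ge\frac{(t_0-t_j)w_j^{-\a}-w_j-|z|}{R_j}=(1+o(1))\Big(\frac{R_j}{w_j}\Big)^{\a}\to\infty .
\]
The same holds for $L'_j$ and $v'_j$. The bases $(v_j,v'_j)$ converge to a basis. So for large $j$ the pair $L_j,L'_j$ satisfies the hypotheses of Lemma~\ref{cross} in the coordinates $p=xv_j+yv'_j$.

Fix such a $j$ with $t_j<t_0$. The hypotheses of the lemma are open, so $Z(h_C-h_{C'})\le4$ for all regular bodies $C$ and $C'$ close to $K_{t_j}$ and $K'_{t_j}$. By Sturm's theorem the same bound holds after flowing $C$ and $C'$ for time $t_0-t_j$. By Lemma~\ref{basic}(iii) the resulting bodies are as close as we like to $K_{t_0}$ and $K'_{t_0}$. This contradicts $Z\ge6$ at time $t_0$.
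\end{proof}

\begin{theorem}\label{unique}
Let $\a>\frac13$. A compact ancient solution $\{K_t\}$ which is not a shrinking circle coincides, up to symmetries, with the solution $\{O_t\}$ of Theorem~\ref{oval}.
\end{theorem}

\begin{proof}
We extend the solution to its maximal interval and translate time so that $T(K_t)=-t$. By Proposition~\ref{thin}, $\rho(K_t)\in(\frac34,1)$ for all sufficiently negative $t$. Fix such a $t$. By \eqref{rhoO} there is $s<-1$ with $\rho(O_s)=\rho(K_t)$.

Dilate $O_s$ by the factor $\la$ that makes its perimeter equal to that of $K_t$. The Fourier coefficients of order $0$ of the two support functions then agree, and the complex coefficients of order $2$ have the same modulus. A rotation makes the latter equal. A translation then matches the coefficients of order $1$ without changing the others. We obtain a similarity $S$ of ratio $\la$ such that
\[
f=h_{K_t}-h_{SO_s}
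\]
is orthogonal to all trigonometric polynomials of degree at most $2$. The body $SO_s$ is the slice at time $t$ of the non-circular ancient solution $\tau\mapsto SO_{s+\la^{-1-\a}(\tau-t)}$. So $Z(f)\le4$ by Proposition~\ref{four}, and $f=0$ by the Sturm--Hurwitz theorem.

Thus $K_t=SO_s$. Comparing lifetimes gives $t=\la^{1+\a}s$, and flowing forward gives
\begin{equation}\label{similar}
K_\tau=SO_{\la^{-1-\a}\tau}\qquad\text{for all }\tau\in[t,0).
\end{equation}

We must still remove the dependence of $S$ on $t$. By \eqref{rhoO} there is a last time $s_*$ with $\rho(O_{s_*})=\frac34$, and $s<s_*<-1$. By \eqref{similar}, $\la^{1+\a}s_*$ is the last time $\tau$ at which $\rho(K_\tau)=\frac34$. Hence $\la$ does not depend on $t$. All the similarities $S$ therefore have the same ratio and map $O_{-1}$ onto the same compact body $K_{-\la^{1+\a}}$. So they converge along some sequence $t\to-\infty$, and the limit satisfies \eqref{similar} for all $\tau<0$.
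\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By Proposition~\ref{classical} it is enough to consider weak solutions. By Proposition~\ref{ends}, either all slices of such a solution are compact or none is. Theorem~\ref{unique} covers the first case and Theorem~\ref{noncompact} the second.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The list of four solutions is Theorem~\ref{thm2}, and (i) is part of Theorem~\ref{oval}. For $\a\in(\frac12,1]$, \cite[Theorem 1.1]{BCNSWW} provides a compact convex ancient solution in a strip, and for $\a>1$ the paper clip is one. These are not circles, so (ii) and (iii) follow from Theorem~\ref{unique}. We saw in Section~\ref{sec:ancient} that for $\a>1$ the translator and the paper clip are not $C^\infty$.
\end{proof}

\end{document}
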